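\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Ma}{\mathsf{M}}
\newcommand{\Fr}{\mathscr{F}}
\newcommand{\Cone}{\mathscr{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wM}{\widetilde{M}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Div}{div}


\begin{document}

\title{Closed Finsler manifolds of scalar flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

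\begin{abstract}
By Schur's lemma, a Riemannian manifold of dimension $n\geq3$ whose sectional curvature is isotropic is a space form. The Finsler metrics of scalar flag curvature, in contrast, form an infinite-dimensional class, which contains all regular solutions of Hilbert's fourth problem.

We prove that the Riemannian trichotomy reappears on closed manifolds. If a closed Finsler manifold of dimension $n\geq 3$ has scalar flag curvature, then either its universal cover is diffeomorphic to the standard sphere, or the metric is locally Minkowskian or hyperbolic up to a closed $1$-form. Neither reversibility nor a sign of the curvature is assumed. We also prove Beltrami's theorem for closed Finsler manifolds: in every dimension $n\geq2$, a locally projectively flat $C^2$ metric has the same geodesics as a Riemannian metric of constant curvature. This fails for $C^1$ metrics.
\end{abstract}

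\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
A Finsler metric $F$ is of {\it scalar flag curvature} if its flag curvature $\K=\K(x,y)$ depends on the flagpole $y\in T_xM$ but not on the plane containing it. In dimension $n\geq3$, the Riemannian metrics with this property are those of constant curvature. The Finslerian class is far larger. It contains the metrics of constant flag curvature, and it contains the {\it locally projectively flat} metrics, whose geodesics are straight lines in suitable charts. The latter are the subject of Hilbert's fourth problem and already depend on arbitrary functions; see Pogorelov \cite{Pog} and, for a recent treatment of the analytic case, Shen \cite{Shen26}. Even among Randers metrics there are examples that are not projectively flat and have nonconstant curvature; see Chen--Zhao \cite{CZ} and the local normal form of Feng \cite{Feng}.

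The classification of metrics of scalar flag curvature is a long-standing problem of Finsler geometry. Its global form reads:

\medskip
{\it Which closed manifolds carry a Finsler metric of scalar flag curvature, and what are the metrics?}
\medskip

\noindent The two basic results both restrict the curvature. Akbar-Zadeh \cite{AZ} proved that a closed Finsler manifold is Riemannian if $\K\equiv-1$ and locally Minkowskian if $\K\equiv0$. Mo and Shen \cite{MS} proved that a metric of {\it negative} scalar flag curvature on a closed manifold of dimension $n\geq3$ is a Randers metric.

For projectively flat metrics, the question is Hilbert's fourth problem on closed manifolds, and it has been studied under the hypothesis that the projective structure is that of a Riemannian space form. \'Alvarez Paiva and Barbosa Gomes \cite{ABG} settled the Euclidean case. \'Alvarez Paiva \cite{AP} settled the spherical case, and the hyperbolic case when $F$ is reversible or $n\leq3$. He points out in \cite{AP} that these are the only flat projective manifolds known to carry a $C^2$ projective Finsler metric in the compact setting. There are many other candidates, among them the complete affine manifolds and the quotients of divisible convex sets \cite{Ben}.

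Our starting point is the method of Li and Zhao \cite{LZ}, who classified the forward complete projectively flat metrics of constant nonpositive flag curvature on domains of $\R^n$; see also Li--Liu--Zhang \cite{LLZ}. They write a unit-speed geodesic as $x+f(t)y$ and use the Schwarzian equation
\[
2f'''f'-3(f'')^2=4\K\,(f')^2 .
\]
Solving this single equation on each line, and discarding the solutions that are incompatible with completeness, they determine the domain. The metric is then recovered from data attached to the endpoints of the lines, by means of first-order equations of Funk type.

The Schwarzian equation says that $f$ is a quotient of two solutions of
\begin{equation}\label{Hill}
\ddot T+\K\,T=0 .
\end{equation}
In this form it makes sense for every metric of scalar flag curvature, since it is the Jacobi equation. When $\K$ varies it cannot be solved explicitly. We show that compactness makes up for this.

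\subsection{Main results}
Our contributions are the following.
\begin{enumerate}[{\rm (I)}]
\item \textbf{Trichotomy.} A determination of the universal covers of closed manifolds of scalar flag curvature, and of all the metrics when the fundamental group is infinite (Theorem~\ref{mainA}).
\item \textbf{Beltrami's theorem on closed manifolds.} A determination of all closed flat projective manifolds that carry a $C^2$ projective Finsler metric (Theorem~\ref{mainB}).
\end{enumerate}
Throughout, {\it closed} means compact, connected and without boundary. Finsler metrics are strongly convex and possibly irreversible, and they are smooth off the zero section unless stated otherwise.

\begin{theorem}\label{mainA}
Let $(M,F)$ be a closed Finsler manifold of dimension $n\geq3$ and of scalar flag curvature. Then exactly one of the following occurs:
\begin{enumerate}[\rm (i)]
\item the universal cover of $M$ is diffeomorphic to the standard sphere $\Sp^n$;
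\item $M$ carries a flat Riemannian metric, and $F=\psi+\beta$, where $\psi$ is a locally Minkowskian metric that is parallel with respect to it and $\beta$ is a closed $1$-form;
\item $F=\alpha+\beta$, where $\alpha$ is a Riemannian metric of constant negative curvature and $\beta$ is a closed $1$-form.
\end{enumerate}
\end{theorem}

Conversely, all Finsler metrics in (ii) and (iii) are locally projectively flat, and hence of scalar flag curvature. The theorem therefore classifies the metrics completely when $\pi_1(M)$ is infinite.

\begin{corollary}\label{cor}
Let $n\geq3$.
\begin{enumerate}[\rm (a)]
\item The manifolds $\Sp^1\times\Sp^{n-1}$ and $\mathbb{CP}^k$ $(k\geq2)$, exotic spheres, and closed nilmanifolds other than tori carry no Finsler metric of scalar flag curvature.
\item A metric of scalar flag curvature $\K\leq0$ on a closed $n$-manifold is of type {\rm(ii)} or {\rm(iii)}. If $\K<0$, it is of type {\rm(iii)}.
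\end{enumerate}
\end{corollary}

Part (b) extends the theorem of Mo and Shen to nonpositive curvature, and it identifies the Randers metrics in their conclusion. Our second theorem includes surfaces and needs only two derivatives.

\begin{theorem}\label{mainB}
Let $F$ be a locally projectively flat $C^2$ Finsler metric on a closed manifold $M$ of dimension $n\geq2$. Then $M$ carries a Riemannian metric of constant curvature with the same unparametrized geodesics as $F$. If this curvature is zero, respectively negative, then $F$ is as in Theorem~\ref{mainA}{\rm(ii)}, respectively {\rm(iii)}.
\end{theorem}

In the remaining, spherical, case a smooth $F$ is the sum of a reversible projective metric and a closed $1$-form by \cite[Theorem II]{AP}, and the reversible metrics are those described in \cite{Pog}. Together with these results, Theorem~\ref{mainB} completes the solution of Hilbert's fourth problem for smooth Finsler metrics on closed manifolds.

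\begin{remark}
The hypotheses cannot be dropped. Every Finsler surface has scalar flag curvature, so Theorem~\ref{mainA} needs $n\geq3$. The Funk and Hilbert metrics of smooth strongly convex domains show that compactness is needed. The Hilbert metrics of closed strictly convex projective manifolds are $C^1$ and projectively flat, and they need not come from ellipsoids \cite{Ben}, so Theorem~\ref{mainB} fails in class $C^1$. In case (i) of Theorem~\ref{mainA} the metric need not be projectively flat, as the Randers spheres of constant flag curvature show \cite{BRS}. In that case we determine only the universal cover, not the metrics or the action of the finite group $\pi_1(M)$.
\end{remark}

The main difficulty is to prove projective flatness when there are no conjugate points. Then \eqref{Hill} has at most one bounded solution along each geodesic, up to a factor. The use of bounded solutions goes back to \cite{AZ,MS}, where they are forced to vanish. Here they need not vanish. We use instead that their Wronskians vanish, in an integration by parts of Pestov type \cite{PS}. This leads to an equation of Funk type, whose integrability condition is the missing piece of the Douglas tensor. The vector fields in this argument were suggested by the Grassmannian structure on the space of geodesics (Grossman \cite{Gr}) and by special symplectic connections (Cahen--Schwachh\"ofer \cite{CS}); no result of these two papers is used.

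\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:pre} fixes notation and states the structure equations. Section~\ref{sec:conj} treats manifolds with conjugate points, and Section~\ref{sec:noconj} those without. Section~\ref{sec:flat} studies projectively flat metrics through the endpoints of their lines and proves the main results. Two computations are carried out in Appendices~\ref{appA} and~\ref{appB}.

\section{Preliminaries}\label{sec:pre}

\subsection{Elements from Finsler geometry}
We refer to \cite{BCS,ShenSpray} for the material of this subsection. Let $g_{ij}=\frac12[F^2]_{y^iy^j}$ be the fundamental tensor, $C_{ijk}=\frac12[g_{ij}]_{y^k}$ the Cartan tensor, $G^i$ the geodesic coefficients, and $B^i_{jkl}=G^i_{y^jy^ky^l}$ the Berwald curvature. A dot denotes the derivative along the unit-speed geodesic flow $\varphi_t$ on $SM=\{F=1\}$. Thus $L=\dot C$ is the Landsberg tensor. If $\sigma_0(x)\,dx$ is a smooth positive measure on $M$, the distortion $\tau=\ln(\sqrt{\det g}/\sigma_0)$ is a function on $SM$ satisfying $\tau_{y^k}=g^{ij}C_{ijk}$.

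If $F$ has scalar flag curvature, the normal Jacobi fields along a unit-speed geodesic are sums of fields $T(t)E(t)$, where $E$ is parallel and $T$ solves \eqref{Hill}. Hence a geodesic has conjugate points if and only if some nontrivial solution of \eqref{Hill} has two zeros, and conjugate points have multiplicity $n-1$.

A $C^2$ metric is locally projectively flat if $M$ has a smooth atlas in which Hamel's equations
\begin{equation}\label{Hamel}
F_{x^iy^j}=F_{x^jy^i}
\end{equation}
hold. We shall use two classical theorems.

\begin{theorem}[Douglas; see {\cite[Chapter 13]{ShenSpray}}]\label{Douglas}
Let $n\geq3$ and $P:=G^l_{y^l}/(n+1)$. If $F$ has scalar flag curvature and the functions $G^i-Py^i$ are quadratic in $y$, then $F$ is locally projectively flat.
\end{theorem}

\begin{theorem}[Minkowski; see {\cite[Section 8.1]{Sch}}]\label{Mink}
Let $\psi_1,\psi_2$ be $C^2$ Minkowski norms on $\R^n$. If their Hessians at $y$, restricted to the Euclidean complement $y^\perp$, have the same determinant for every $y\neq0$, then $\psi_1-\psi_2$ is linear.
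\end{theorem}

\subsection{Structure equations}
Let $N\to SM$ be the bundle whose fibre at $y$ is the $g_y$-orthogonal complement of $y$, and let $\Fr\to SM$ be its orthonormal frame bundle. Indices $a,b,c,d,e$ run from $1$ to $n-1$, and repeated indices are summed. The components of tensors on $N$ are functions on $\Fr$.

The Cartan connection induces a metric connection on $N$. Use it to lift to $\Fr$ the geodesic vector field and the horizontal and vertical lifts of the frame vector $e_a$, and call the resulting fields $X$, $H_a$, $V_a$. For a function $A$ on $\Fr$ with values in skew matrices, let $\rho(A)$ be the field that rotates the frame by $e_b\mapsto A_{bc}e_c$. Then $\rho(A)\theta_b=A_{bc}\theta_c$ for the components of a $1$-form $\theta$. Writing $\equiv$ for equality modulo such rotation fields, we have
\[
[\rho(A),X]\equiv0,\qquad [\rho(A),V_b]\equiv A_{bc}V_c,\qquad [\rho(A),H_b]\equiv A_{bc}H_c,
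\]
with equality when $A$ is constant. For a metric of scalar flag curvature, the standard torsion equations are
\begin{equation}\label{torsion}
\begin{gathered}
[V_a,X]\equiv H_a,\qquad [X,H_a]\equiv \K V_a,\qquad [V_a,V_b]\equiv0,\qquad [H_a,H_b]\equiv R_{abc}V_c,\\
[H_a,V_b]\equiv\delta_{ab}X+C_{abc}H_c+\dot C_{abc}V_c ,
\end{gathered}
\end{equation}
where $R_{abc}=-R_{bac}$. Set
\[
\K_a:=V_a\K,\qquad w_a:=\frac{C_{abb}}{n+1}=\frac{V_a\tau}{n+1},\qquad
\Ma_{abc}:=C_{abc}-w_a\delta_{bc}-w_b\delta_{ac}-w_c\delta_{ab}.
\]
Here $\Ma$ is the Matsumoto torsion. Note that $V_aw_b$ and $V_a\K_b$ are symmetric in $a,b$. The following Bianchi identities are classical; in particular, the equation for $\Ma$ is the basis of \cite{MS}. We prove them in Appendix~\ref{appA} in order to fix all signs.

\begin{lemma}\label{Bianchi}
If $n\geq3$ and $F$ has scalar flag curvature, then
\begin{gather}
[V_a,X]=H_a,\qquad [X,H_a]=\K V_a+\rho(A_a),\qquad (A_a)_{bc}=\tfrac13(\K_b\delta_{ac}-\K_c\delta_{ab}),\label{B1}\\
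\ddot w_a+\K w_a=-\tfrac13\K_a,\qquad \ddot\Ma_{abc}+\K\Ma_{abc}=0,\label{B2}\\
\dot\K_a=3H_a\K.\label{B3}
\end{gather}
\end{lemma}

\section{Manifolds with conjugate points}\label{sec:conj}

This section shows that one pair of conjugate points forces the universal cover $\wM$ to be a sphere. The argument follows the ideas of Warner \cite{Wa} on conjugate loci of constant order and of Shen \cite{ShenK1} for $\K\equiv1$.

\begin{theorem}\label{thm:sphere}
Let $(M,F)$ be a closed Finsler manifold of dimension $n\geq3$ and of scalar flag curvature. If some geodesic has conjugate points, then $\wM$ is diffeomorphic to $\Sp^n$.
\end{theorem}

\begin{proof}
Let $\gamma_v$ be the geodesic of $\wM$ with initial velocity $v$, and let $r(v)$ be its first conjugate time. Nontrivial solutions of \eqref{Hill} have simple zeros, so $r$ is finite and smooth on a nonempty open set $\mathcal O\subset S\wM$. Put $\Psi(v):=\varphi_{r(v)}(v)$ and $c(v):=\gamma_v(r(v))$. Fix a point $p$ whose indicatrix $S_p$ meets $\mathcal O$.

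\textbf{Step 1. All geodesics from $p$ refocus.}
Since the multiplicity is $n-1$, the map $d\varphi_{r(v)}$ sends $T_vS_p$ isomorphically onto the vertical space at $\Psi(v)$. Thus $\Psi$ is an immersion on $\mathcal O\cap S_p$, and $dc=dr\otimes\Psi$ there. Suppose that $dr\neq0$ at some point of $\mathcal O\cap S_p$. Near that point $c=\bar c\circ r$ for a curve $\bar c$, and so $\Psi=\bar c\,'\circ r$. Then $\Psi$ is constant on the level sets of $r$. These have dimension $n-2\geq1$, a contradiction.

Hence $r$ and $c$ are locally constant on $\mathcal O\cap S_p$. A limit of directions with conjugate time $r_0$ has a conjugate point at $r_0$, so the components of $\mathcal O\cap S_p$ are closed in $S_p$. Therefore $S_p\subset\mathcal O$, and $r$ and $c$ are constant on $S_p$. The same holds at all points near $p$, so we may regard $r$ and $c$ as smooth maps on a neighbourhood of $p$. With $q:=c(p)$, the immersion $\Psi:S_p\to S_q$ is a diffeomorphism, because $n\geq3$.

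\textbf{Step 2. The cover is a twisted sphere.}
Write $r=r(p)$. Glue the open balls of radius $r$ in $T_p\wM$ and $T_q\wM$ by $tv\sim(r-t)\Psi(v)$, where $v\in S_p$ and $0<t<r$, to obtain a closed manifold $\Sigma$. The maps $tv\mapsto\gamma_v(t)$ and $sv'\mapsto\gamma_{v'}(-s)$ on the two balls agree on the overlap. They define a local $C^1$ diffeomorphism $\Sigma\to\wM$. It is a covering since $\Sigma$ is compact, and hence a $C^1$ diffeomorphism.

\textbf{Step 3. The twist is trivial.}
The Hilbert form $\lambda$ satisfies $\Psi^*\lambda=\lambda+dr$. If $\xi=F_y(p,v)$ and $\xi'=F_y(q,\Psi(v))$, this means that
\[
(dc_p)^*\xi'=\xi+dr_p .
\]
As $v$ varies, the right side sweeps out the boundary of a convex body. So $dc_p$ is invertible, and $\xi\mapsto\xi'$ is the restriction of an affine isomorphism between the two unit codiscs. In particular, both $0$ and $-dr_p$ are interior points of the codisc at $p$. The maps $\xi\mapsto((dc_p)^*)^{-1}(\xi+s\,dr_p)$, $0\leq s\leq1$, therefore give an isotopy from $\xi\mapsto\xi'$ to a linear map, on the level of spheres of rays. The Legendre maps at $p$ and $q$ are also isotopic to linear maps, because Minkowski norms form a convex set. Thus $\Psi$ is isotopic to a linear map, and $\Sigma$ is diffeomorphic to $\Sp^n$. Smooth manifolds that are $C^1$ diffeomorphic are diffeomorphic, which completes the proof.
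\end{proof}

\section{Manifolds without conjugate points}\label{sec:noconj}

This section is devoted to the following theorem, whose hypotheses remain in force throughout.

\begin{theorem}\label{thm:flat}
A closed Finsler manifold of dimension $n\geq3$, of scalar flag curvature and without conjugate points, is locally projectively flat.
\end{theorem}

\subsection{Jacobi functions}
We call a smooth function $T$ on $\Fr$ a {\it Jacobi function} if it satisfies \eqref{Hill}, where the dot is $X$. By \eqref{B2}, the components of $\Ma$ are examples.

\begin{lemma}\label{Wronskian}
Any two Jacobi functions satisfy $T_1\dot T_2-\dot T_1T_2=0$.
\end{lemma}

\begin{proof}
The Wronskian is a constant $k$ along each orbit of $X$. If $k\neq0$, the argument of $T_1+iT_2$ has derivative $k/(T_1^2+T_2^2)$. This is bounded away from zero, because $\Fr$ is compact. Then $T_1$ has infinitely many zeros on the orbit, which gives conjugate points.
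\end{proof}

We now modify $V_a$ and $H_a$ so as to remove the rotation term in \eqref{B1}. Put
\[
(W_a)_{bc}:=w_b\delta_{ac}-w_c\delta_{ab},\qquad \cV_a:=V_a-\rho(W_a),\qquad \cH_a:=H_a+\rho(\dot W_a).
\]
By \eqref{B2} we have $A_a=-(\ddot W_a+\K W_a)$, so \eqref{B1} becomes
\begin{equation}\label{comm}
[\cV_a,X]=\cH_a,\qquad [X,\cH_a]=\K\cV_a .
\end{equation}
Give $\Fr$ the smooth measure dual to the framing by $X$, $H_a$, $V_a$ and a basis of constant rotation fields. The divergence of a member of the framing is minus the trace of its adjoint action. Thus \eqref{torsion} gives $\Div X=0$ and $\Div V_a=(n+1)w_a$, while constant rotation fields are divergence free. Also $\rho(W_a)=\sum_{b\neq a}w_b\Omega_{ba}$, where $\Omega_{ba}$ is the constant rotation $e_b\mapsto e_a$, $e_a\mapsto-e_b$. Hence $\Div\rho(W_a)=(n-2)w_a$, and with \eqref{comm} we obtain
\begin{equation}\label{div}
\Div\cV_a=3w_a,\qquad \Div\cH_a=-3\dot w_a .
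\end{equation}

The next proposition is the key step.

\begin{proposition}\label{key}
The following hold:
\begin{enumerate}[\rm (a)]
\item if $\phi$ is a smooth function on $\Fr$ with $X\phi=0$, then $\cV_a\phi$ is a Jacobi function, with derivative $-\cH_a\phi$;
\item every Jacobi function $T$ satisfies
\[
\cD_aT:=\cV_a\dot T+\cH_aT+3(w_a\dot T-\dot w_aT)=0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is immediate from \eqref{comm}. For (b), equations \eqref{comm} and \eqref{B2} give
\[
X\cV_a\dot T=-\K\cV_aT-\K_aT-\cH_a\dot T,\qquad
X\cH_aT=\cH_a\dot T+\K\cV_aT,\qquad
X(w_a\dot T-\dot w_aT)=\tfrac13\K_aT .
\]
Fix $a$ and set $\phi:=\cD_aT$. The three identities show that $X\phi=0$, so $Z:=\cV_a\phi$ is a Jacobi function by (a). In view of \eqref{div},
\[
\phi=\Div(\dot T\,\cV_a+T\,\cH_a).
\]
Integrating by parts and using Lemma~\ref{Wronskian}, we find
\[
\int_\Fr\phi^2=-\int_\Fr(\dot T\,\cV_a\phi+T\,\cH_a\phi)=\int_\Fr(T\dot Z-\dot TZ)=0.\qedhere
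\]
\end{proof}

\subsection{Projective flatness}
Define three skew tensors by
\[
s_{ab}:=V_a\dot w_b-V_b\dot w_a,\qquad \kappa_{ab}:=w_a\dot w_b-\dot w_aw_b,\qquad \sigma_{ab}:=s_{ab}+2\kappa_{ab}.
\]
Since $V_a\dot w_b=H_aw_b+XV_aw_b$ and $V_aw_b$ is symmetric, we also have
\begin{equation}\label{sH}
s_{ab}=H_aw_b-H_bw_a .
\end{equation}
Our aim is to show that $\sigma$ vanishes.

\begin{lemma}\label{sigmaint}
We have $X\sigma_{ab}=0$.
\end{lemma}

\begin{proof}
Let $\chi_{ab}:=\K_aw_b-\K_bw_a$ and $h_{ab}:=H_a\dot w_b-H_b\dot w_a$. By \eqref{B1} and \eqref{B2}, differentiating the definition of $s$ gives $\dot s=-\chi-h$, and differentiating \eqref{sH} gives $\dot s=h-\frac13\chi$. Hence $\dot s=-\frac23\chi$. On the other hand, \eqref{B2} yields $\dot\kappa=\frac13\chi$.
\end{proof}

\begin{lemma}\label{sigmaT}
If $T$ is a Jacobi function, then $\sigma=0$ on the open set $\{T\neq0\}$.
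\end{lemma}

\begin{proof}
On this set let $u:=\dot T/T$, so that $\dot u=-u^2-\K$. If $\Omega$ is a constant rotation field, then $\Omega T$ is a Jacobi function, and Lemma~\ref{Wronskian} gives $\Omega u=0$. Therefore $\cV_au=V_au=:u_a$ and $[V_a,V_b]u=0$. From \eqref{B1} we get
\begin{equation}\label{udot}
Xu_a=-2uu_a-\K_a-H_au,\qquad XH_au=-2uH_au-H_a\K+\K u_a .
\end{equation}
Consider the functions
\[
\zeta_a:=H_au+uu_a+\tfrac13\K_a,\qquad \eta_a:=u_a+2(uw_a-\dot w_a),\qquad \theta_a:=\cV_a\ln|T|-w_a .
\]
Combining \eqref{udot} with \eqref{B3} and with \eqref{B2}, respectively, we obtain
\[
\dot\zeta_a=-3u\zeta_a,\qquad \dot\eta_a=-u\eta_a-\zeta_a .
\]
Next, Proposition~\ref{key}(b), divided by $T$, reads
\[
u_a+u\,\cV_a\ln|T|+\cH_a\ln|T|+3(uw_a-\dot w_a)=0.
\]
Since $X\cV_a\ln|T|=u_a-\cH_a\ln|T|$, it follows that $\dot\theta_a=u\theta_a+2\eta_a$. The three equations can be written as
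\begin{equation}\label{chain}
X(T^3\zeta_a)=0,\qquad X(T\eta_a)=-(T^3\zeta_a)\,T^{-2},\qquad X(\theta_a/T)=2(T\eta_a)\,T^{-2}.
\end{equation}

Let $z$ be a forward recurrent point of $X$ with $T(z)\neq0$. Then $T$ has no zero on the forward orbit of $z$. Indeed, it would change sign at such a zero, and recurrence would produce a second one. By \eqref{chain}, $T^3\zeta_a$ is constant on this orbit. If the constant were nonzero, $T\eta_a$ would be strictly monotone, contrary to recurrence. So $\zeta_a=0$ on the orbit, and $T\eta_a$ is constant there. The same argument applied to $\theta_a/T$ gives $\eta_a=0$.

Recurrent points are dense by Poincar\'e's theorem. Hence, on all of $\{T\neq0\}$,
\begin{equation}\label{Funk}
H_au+uV_au=-\tfrac13\K_a,\qquad V_au=2(\dot w_a-uw_a).
\end{equation}
Applying $[V_a,V_b]u=0$ to the second equation, we conclude that
\[
0=2s_{ab}-2(u_aw_b-u_bw_a)=2s_{ab}+4\kappa_{ab}=2\sigma_{ab}.\qedhere
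\]
\end{proof}

\begin{remark}
The first equation in \eqref{Funk} is the intrinsic counterpart of Berwald's equation for the projective factor. In constant curvature, Berwald's equation gives the Funk-type equations used in \cite{LZ}.
\end{remark}

\begin{proposition}\label{sigmazero}
The tensor $\sigma$ vanishes identically.
\end{proposition}

\begin{proof}
By Lemma~\ref{sigmaint} and Proposition~\ref{key}(a), each $\cV_c\sigma_{ab}$ is a Jacobi function. On the open set where it is nonzero, $\sigma$ vanishes by Lemma~\ref{sigmaT}, and so do the derivatives of $\sigma$. That set is thus empty, which means that $\cV_c\sigma_{ab}=0$ on $\Fr$.

Since $\cV_a\dot w_b=V_a\dot w_b-\dot w_aw_b+\delta_{ab}w_c\dot w_c$, we have
\[
\sigma_{ab}=(\cV_a+w_a)\dot w_b-(\cV_b+w_b)\dot w_a .
\]
The weight $\omega:=e^{-2\tau/(n+1)}$ satisfies $\cV_a\omega=-2w_a\omega$, so $\Div(\omega\cV_a)=\omega w_a$ by \eqref{div}. Consequently,
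\[
\frac12\int_\Fr\omega\,\sigma_{ab}\sigma_{ab}=\int_\Fr\omega\,\sigma_{ab}(\cV_a+w_a)\dot w_b=-\int_\Fr\omega\,\dot w_b\,\cV_a\sigma_{ab}=0.\qedhere
\]
\end{proof}

It remains to recognize the Douglas tensor. Write $B_{abc,d}:=g(B(e_a,e_b,e_c),e_d)$. The following pointwise statement is proved in Appendix~\ref{appB}.

\begin{lemma}\label{Berwald}
Suppose that $\cD_a\Ma_{bcd}=0$, $\Ma_{abe}\dot\Ma_{ecd}=\dot\Ma_{abe}\Ma_{ecd}$ and $\sigma=0$. Then there is a symmetric tensor $E$ such that
\begin{equation}\label{Bform}
B_{abc,d}=E_{ab}\delta_{cd}+E_{bc}\delta_{ad}+E_{ac}\delta_{bd}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
The hypotheses of Lemma~\ref{Berwald} hold by Proposition~\ref{key}, Lemma~\ref{Wronskian} and Proposition~\ref{sigmazero}. Extend $E$ by $E(y,\cdot)=0$ and by homogeneity of degree $-1$. As $B^i_{jkl}y^l=0$, equation \eqref{Bform} means that
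\[
B^i_{jkl}=E_{jk}\delta^i_l+E_{kl}\delta^i_j+E_{jl}\delta^i_k+Q_{jkl}y^i
\]
for some tensor $Q$. Contraction with $y^l$ gives $Q_{jkl}y^l=-E_{jk}$. Taking the trace in $i,l$ then gives $E_{jk}=P_{y^jy^k}$. Hence
\[
[G^i-Py^i]_{y^jy^ky^l}=Q'_{jkl}\,y^i,\qquad Q'_{jkl}:=Q_{jkl}-P_{y^jy^ky^l},
\]
and $Q'$ is homogeneous of degree $-2$. Since $[G^i-Py^i]_{y^i}=0$, differentiating in $y^i$ and summing yields $(n-2)Q'=0$. So $G^i-Py^i$ is quadratic, and Theorem~\ref{Douglas} applies.
\end{proof}

\section{Closed projectively flat Finsler manifolds}\label{sec:flat}

In this section $n\geq2$, and $F$ is a locally projectively flat $C^2$ metric on a closed manifold $M$. We first determine the shape of $\wM$ and then recover the metric from the endpoints of the lines.

\subsection{The universal cover}
Let $p$ be a point of a convex chart in which \eqref{Hamel} holds. The $1$-form $F_{y^i}(x,x-p)\,dx^i$ is closed away from $p$. It is bounded above by $F$, with equality only in the radial direction. Hence shortest paths are straight in these charts, and the transition maps are projective. We obtain a developing map $\dev:\wM\to\Sp^n$ to the sphere of rays in $\R^{n+1}$, for which the deck group $\Gamma$ acts by projective transformations. Any two points of $\wM$ are joined by a shortest path, and it develops onto an arc of a great circle.

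\begin{lemma}\label{shape}
Either $\dev$ is a diffeomorphism onto $\Sp^n$, or it is a diffeomorphism onto a convex domain $\Omega$ in an open hemisphere.
\end{lemma}

\begin{proof}
Fix $p\in\wM$. Let $\mathcal O_p$ be the set of directions for which the half circle from $\dev(p)$ to $-\dev(p)$ lifts to a path starting at $p$. This set is open, and the endpoint of the lift is locally constant on it. By the first variation formula, so is the $F$-length of the lift. The lifts belonging to one component of $\mathcal O_p$ therefore stay in a compact set. It follows that their limits also lift, so the component is closed.

If some $\mathcal O_p$ is nonempty, then all the half circles lift, with a common endpoint. This gives a continuous section of $\dev$ over $\Sp^n$, and $\dev$ is a diffeomorphism. Otherwise, any two distinct points of $\wM$ are joined by a path that develops onto an arc shorter than $\pi$. Then $\dev$ is injective, and the cone over its image is open, convex and does not contain the origin.
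\end{proof}

\subsection{Global characterization of metrics}
Assume the second alternative of Lemma~\ref{shape}. We identify $\wM$ with $\Omega$, viewed in an affine chart, and denote by $\Cone\subset\R^{n+1}$ the open cone over $\Omega$.

Equation \eqref{Hamel} and homogeneity give $y^kF_{x^ky^iy^j}=0$ in the sense of distributions. Thus
\begin{equation}\label{line}
F_{yy}(x+ty,y)=F_{yy}(x,y).
\end{equation}
Since $g=dF\otimes dF+FF_{yy}$, where $dF=F_y$, we can define
\[
\Theta(x,y):=F\,(\det g)^{-1/(n+1)}=\Big(|y|^{-2}\det\big(F_{yy}|_{y^\perp}\big)\Big)^{-1/(n+1)} .
\]
This function is positive and continuous for $y\neq0$, is $1$-homogeneous in $y$, and is constant along lines by \eqref{line}. By Theorem~\ref{Mink}, it determines $F$ up to a $1$-form.

We may regard $\Theta$ as a positively $1$-homogeneous function of the bivector $(1,x)\wedge(0,y)$. It is then defined at $Z\wedge Y$ for all $Z\in\Cone$ and $Y\notin\R Z$, and it does not depend on the affine chart. Indeed, let a change of chart be given by a matrix $A$ with $|\det A|=1$, and write $A(1,x)=\mu\,(1,x')$. Its Jacobian is $\pm\mu^{-(n+1)}$, so $\Theta$ is multiplied by $\mu^{-2}$. The same factor appears in $(1,x')\wedge(0,y')=\mu^{-2}A(1,x)\wedge A(0,y)$.

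\begin{proposition}\label{endpoint}
For every $Q\in\partial\Cone\setminus\{0\}$, the functions
\[
\ell^+_Q(Z):=\Theta(Z\wedge Q),\qquad \ell^-_Q(Z):=\Theta(Q\wedge Z),\qquad Z\in\Cone,
\]
are restrictions of linear functionals on $\R^{n+1}$.
\end{proposition}

\begin{proof}
It suffices to treat $\ell^+_Q$, since $\ell^-_Q$ is the same function for the reverse metric. Choose the chart whose hyperplane at infinity supports $\Cone$ at $Q$. Then $Q=(0,y)$, and $x_t:=x+ty$ lies in $\Omega$ for all $x\in\Omega$ and $t\geq0$. We must show that $\Theta(\cdot,y)$ is affine.

Fix $x$. The ray $x_t$ leaves every compact subset of $\Omega$, so it has infinite length: $\int_0^\infty F(x_t,y)\,dt=\infty$. Hence there is a sequence of times $t\to\infty$ along which
\begin{equation}\label{seq}
t^2F(x_t,y)\longrightarrow\infty .
\end{equation}
All limits below are taken along this sequence. For $z\in\R^n$ put
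\[
\Lambda_t(z):=\frac{\Theta(x_t,z)}{\Theta(x_t,y)},\qquad \|z\|_t:=\frac{g_{(x_t,y)}(z,z)^{1/2}}{F(x_t,y)} .
\]
Both expressions are independent of coordinates, and they are unchanged when $y$ and $z$ are scaled together. They therefore come from continuous functions on a bundle over the compact space $SM$. Consequently, uniformly in $t$, the function $\Lambda_t$ is comparable to $\|\cdot\|_t$ and is uniformly continuous on $\|\cdot\|_t$-bounded sets.

Let $v$ range over a compact convex set $\mathcal K\ni0$ with $x-\mathcal K\subset\Omega$, and take $z=y+v/t$. Since $x_t=(x-v)+tz$ and $\Theta$ is constant along lines,
\begin{equation}\label{lim}
\Lambda_t(z)=\frac{\Theta(x-v,\,y+v/t)}{\Theta(x,y)}\longrightarrow\frac{\Theta(x-v,y)}{\Theta(x,y)}
\end{equation}
uniformly on $\mathcal K$. The function $\mu_t(v):=F_{y^i}(x_t,y)z^i/F(x_t,y)$ is affine in $v$, and $\mu_t(0)=1$. By \eqref{line} and \eqref{seq},
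\[
\|z-\mu_t(v)y\|_t^2=\frac{F_{y^iy^j}(x,y)v^iv^j}{t^2F(x_t,y)}\longrightarrow0 .
\]
As $\|y\|_t=1$, it follows from \eqref{lim} that, for large $t$, $|\mu_t|$ is bounded above and bounded away from zero on $\mathcal K$. So $\mu_t>0$ on $\mathcal K$, and $\Lambda_t(\mu_t(v)y)=\mu_t(v)$. Uniform continuity now gives $\Lambda_t(z)-\mu_t(v)\to0$. Thus the right side of \eqref{lim} is a limit of affine functions of $v$, and so it is affine.
\end{proof}

\begin{proposition}\label{dichotomy}
Either $\Cone$ is a half-space, or $\Omega$ is an ellipsoid in a suitable affine chart.
\end{proposition}

\begin{proof}
The functionals $\ell^\pm_Q$ are positive on $\Cone$. They vanish at $Q$, because $\ell^\pm_Q(Z+Q)=\ell^\pm_Q(Z)$. They also depend continuously on $Q$. A convex function with a continuous selection of subgradients is differentiable, so $\Cone$ has a unique supporting hyperplane at every $Q\in\partial\Cone\setminus\{0\}$.

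If $\overline\Cone$ contains a line $\R Q$, then every supporting hyperplane passes through $Q$. There is then only one, and $\Cone$ is a half-space. Suppose from now on that $\overline\Cone$ contains no line, and choose a chart in which $\Omega$ is bounded. We claim that
\begin{equation}\label{recip}
\ell^+_Q(Q')=\ell^-_{Q'}(Q),\qquad \forall\,Q,Q'\in\partial\Cone\setminus\{0\}.
\end{equation}
If $Q+Q'\in\Cone$, we evaluate both functionals at $Q+Q'$ and find that both sides equal $\Theta(Q'\wedge Q)$. Otherwise the supporting hyperplane at $Q+Q'$ contains $Q$ and $Q'$, and both sides vanish by uniqueness.

Let $Q'$ in \eqref{recip} run through a basis of $\R^{n+1}$ contained in $\partial\Cone$. This shows that $\ell^+_Q(Z)=b(Z,Q)$ for a bilinear form $b$. The quadratic form $b(Z,Z)$ vanishes on $\partial\Cone$. It is positive on $\Cone$, since each point of $\Cone$ is a sum of two boundary vectors. Hence some quadratic polynomial is positive on the bounded convex domain $\Omega$ and vanishes on $\partial\Omega$. Restricting it to lines, we see that its quadratic part is negative definite and that $\Omega$ is its positivity set.
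\end{proof}

We now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem~\ref{mainB}]
By Lemma~\ref{shape} and Proposition~\ref{dichotomy}, there are three cases.

\textbf{Case 1: $\wM=\Sp^n$.} The group $\Gamma$ is finite, so it preserves an inner product on $\R^{n+1}$. The associated round metric descends to $M$.

\textbf{Case 2: $\Omega=\R^n$.} By Proposition~\ref{endpoint}, each $\Theta(\cdot,y)$ is a positive affine function on $\R^n$, and hence is constant. By Theorem~\ref{Mink}, $F=\psi_0+\beta_0$, where $\psi_0:=F(0,\cdot)$ and $\beta_0$ is a $1$-form. The group $\Gamma$ acts affinely, and $\psi_0\circ A-\psi_0$ is linear for the linear part $A$ of each of its elements. So these linear parts preserve the norm $\psi_0(y)+\psi_0(-y)$, and their closure is a compact group. This group preserves an inner product, which gives a flat metric on $M$. Averaging $\psi_0$ over the group gives an invariant Minkowski norm $\psi$ for which $\psi-\psi_0$ is linear. Then $\psi$ and $\beta:=F-\psi$ descend to $M$, and $\beta$ is closed by \eqref{Hamel}.

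\textbf{Case 3: $\Omega$ is an ellipsoid.} Its Klein metric $\alpha$ is $\Gamma$-invariant and descends to $M$. Thus Proposition~\ref{endpoint} applies to the function $\Theta_\alpha$ of $\alpha$ as well. The quotient $\Theta/\Theta_\alpha$ is a function of the ordered pair of endpoints of a chord. Supporting functionals at a boundary point are proportional, so the quotient does not change when one endpoint moves and the other stays fixed. It is therefore constant. Since $\Theta_{k\alpha}=k^{(1-n)/(n+1)}\Theta_\alpha$ for $k>0$, we may rescale $\alpha$ so that $\Theta=\Theta_\alpha$. By Theorem~\ref{Mink}, $\beta:=F-\alpha$ is a $1$-form, and it is closed by \eqref{Hamel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
If $F$ has conjugate points, then (i) holds by Theorem~\ref{thm:sphere}. If it has none, then $F$ is locally projectively flat by Theorem~\ref{thm:flat}, and Theorem~\ref{mainB} gives one of (i)--(iii). The cases exclude each other, because $\pi_1(M)$ is respectively finite, infinite and virtually abelian, and not virtually abelian.
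\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The manifolds in (a) are not covered by the standard sphere and carry no flat or hyperbolic metric. If $\K\leq0$, then $\wM$ is noncompact by the Cartan--Hadamard theorem, so (i) is excluded. In case (ii), the function $(F/\psi)^{1/2}$ solves \eqref{Hill} along every geodesic. This follows from the formula $\K F^2=P^2-y^kP_{x^k}$, where $P=y^kF_{x^k}/(2F)$ in affine coordinates. Evaluating \eqref{Hill} at a maximum point of this function on $SM$ gives $\K\geq0$ at that point. So (ii) is excluded when $\K<0$.
\end{proof}

\appendix

\section{The Bianchi identities}\label{appA}

\begin{proof}[Proof of Lemma~\ref{Bianchi}]
By \eqref{torsion}, we can write $[V_a,X]=H_a+\rho(\Pi_a)$ and $[X,H_a]=\K V_a+\rho(A_a)$. Here $\Pi_{abc}:=(\Pi_a)_{bc}$ and $A_{abc}:=(A_a)_{bc}$ are skew in $b,c$. The $V_c$-component of the Jacobi identity for $(X,V_a,V_b)$ gives $\Pi_{abc}=\Pi_{bac}$. A tensor that is symmetric in $a,b$ and skew in $b,c$ vanishes, so $\Pi=0$.

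The $V_c$-component of the Jacobi identity for $(X,H_a,V_b)$ is
\begin{equation}\label{J1}
\ddot C_{abc}+\K C_{abc}=A_{abc}-R_{abc}-\K_b\delta_{ac}.
\end{equation}
The $H_c$- and $V_c$-components of the Jacobi identity for $(X,H_a,H_b)$ are
\begin{equation}\label{J2}
R_{abc}=A_{bac}-A_{abc},\qquad \dot R_{abc}=(H_a\K)\delta_{bc}-(H_b\K)\delta_{ac}.
\end{equation}
Symmetrizing \eqref{J1} in all indices gives
\[
\ddot C_{abc}+\K C_{abc}=-\tfrac13(\K_a\delta_{bc}+\K_b\delta_{ac}+\K_c\delta_{ab}).
\]
The trace and the trace-free part of this identity are \eqref{B2}. The tensors
\[
A^0_{abc}:=\tfrac13(\K_b\delta_{ac}-\K_c\delta_{ab}),\qquad R^0_{abc}:=\tfrac13(\K_a\delta_{bc}-\K_b\delta_{ac})
\]
then satisfy \eqref{J1} and the first equation of \eqref{J2}. By \eqref{J1} we have $A-A^0=R-R^0$, so this difference is totally skew. By \eqref{J2} it equals $-2$ times itself, so it vanishes. This proves \eqref{B1}. Since $n\geq3$, we can take $b=c\neq a$ in the second equation of \eqref{J2}, which gives \eqref{B3}.
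\end{proof}

\section{The Berwald curvature}\label{appB}

\begin{proof}[Proof of Lemma~\ref{Berwald}]
Denote the horizontal Berwald derivative by ${}_|$ and the derivative in $y$ by ${}_\cdot$. The Ricci identity applied to $g_{ij|k}=-2L_{ijk}$ and $g_{ij\cdot l}=2C_{ijl}$ gives
\[
g_{jp}B^p_{ikl}+g_{ip}B^p_{jkl}=2(C_{ijl|k}+L_{ijk\cdot l}).
\]
The horizontal Berwald and Cartan derivatives differ by $L$, and the vertical ones differ by $C$. In the frame $(e_a)$ the identity becomes $B_{abc,d}+B_{abd,c}=2Z_{ab,cd}$, where
\[
Z_{ab,cd}=H_aC_{bcd}+V_b\dot C_{acd}+C_{abe}\dot C_{ecd}-\dot C_{abe}C_{ecd}.
\]
As $Z$ is symmetric in $a,b$, we may rewrite this as
\begin{equation}\label{Z}
Z_{ab,cd}=\tfrac12(Y_{a,bcd}+Y_{b,acd})+C_{abe}\dot C_{ecd}-\dot C_{abe}C_{ecd},\qquad Y_{a,bcd}:=H_aC_{bcd}+V_a\dot C_{bcd}.
\end{equation}
For a $2$-tensor $E$ put
\[
\{E\}:=\tfrac12(E_{ac}\delta_{bd}+E_{ad}\delta_{bc}+E_{bc}\delta_{ad}+E_{bd}\delta_{ac}).
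\]
We substitute $C_{abc}=\Ma_{abc}+w_a\delta_{bc}+w_b\delta_{ac}+w_c\delta_{ab}$ into \eqref{Z}. The terms quadratic in $\Ma$ cancel by hypothesis.

\textbf{Terms linear in $\Ma$.}
Let $U_{a,bcd}:=w_a\dot\Ma_{bcd}-\dot w_a\Ma_{bcd}$ and $\bar U_{cd}:=U_{e,ecd}$. Expanding $\cD_a\Ma_{bcd}=0$ gives
\[
H_a\Ma_{bcd}+V_a\dot\Ma_{bcd}=-3U_{a,bcd}+U_{b,acd}+U_{c,abd}+U_{d,abc}-\delta_{ab}\bar U_{cd}-\delta_{ac}\bar U_{bd}-\delta_{ad}\bar U_{bc}.
\]
So the $Y$-terms of \eqref{Z} contribute
\[
-U_{a,bcd}-U_{b,acd}+U_{c,abd}+U_{d,abc}-\delta_{ab}\bar U_{cd}-\{\bar U\}.
\]
The products in \eqref{Z} contribute
\[
U_{a,bcd}+U_{b,acd}+\delta_{ab}\bar U_{cd}-U_{c,abd}-U_{d,abc}-\bar U_{ab}\delta_{cd}.
\]
The sum is $-\bar U_{ab}\delta_{cd}-\{\bar U\}$.

\textbf{Terms free of $\Ma$.}
By \eqref{sH}, we have $H_aw_b+V_a\dot w_b=S_{ab}+s_{ab}$ with $S$ symmetric. The $Y$-terms contribute $S_{ab}\delta_{cd}+\{S+s\}$, and the products contribute $\{2\kappa\}$. The sum is $S_{ab}\delta_{cd}+\{S\}+\{\sigma\}$.

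Since $\sigma=0$, we obtain $Z_{ab,cd}=E_{ab}\delta_{cd}+\{E\}$ with $E:=S-\bar U$. Thus the difference of the two sides of \eqref{Bform} is skew in $c,d$. It is also symmetric in $a,b,c$, and hence it vanishes.
\end{proof}

\end{document}
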